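\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,slashed}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\sD}{\slashed D}
\newcommand{\Du}{\bar D_u}
\newcommand{\Dv}{\bar D_v}
\newcommand{\ua}{\underline\alpha}
\newcommand{\uL}{\underline L}
\newcommand{\E}{\mathcal E}
\newcommand{\uE}{\underline{\mathcal E}}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
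\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Yang--Mills--Higgs fields on Reissner--Nordstr\"om black holes,\\ from Schwarzschild to extremality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small solutions of the massless Yang--Mills--Higgs equations outside a Reissner--Nordstr\"om black hole exist globally and settle down to a Coulomb field. The gauge group is any compact connected Lie group, no symmetry is assumed, and the charge of the gauge field need not vanish. The estimates are uniform in the black hole parameters on the closed range $|e|\le M$. Special cases are the asymptotic stability of small Yang--Mills fields on Schwarzschild and of small solutions of the Maxwell--charged scalar field system on extremal Reissner--Nordstr\"om. The proof reduces the equations to a system of charged scalar waves with strong null forms. Following an idea of Angelopoulos and Unger, we then propagate a hierarchy of estimates weak enough to allow growth of transversal derivatives along the event horizon. For more regular data, we afterwards improve the decay of the radiation field to the almost sharp rate $\tau^{-1+\eta}$.
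\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and the main result}

Let $G$ be a compact connected Lie group acting orthogonally on $\mathbb R^d$, and fix an invariant inner product on its Lie algebra $\mathfrak g$. We study the Yang--Mills--Higgs system
\begin{equation}\label{YMH}
D^\mu F_{\mu\nu}=\phi\wedge D_\nu\phi,\qquad D^\mu D_\mu\phi=\Upsilon'(\phi)
\end{equation}
on the exterior of a Reissner--Nordstr\"om black hole with mass $M>0$ and charge $|e|\le M$. Here $D=\nabla+A$ is a connection on the trivial $G$-bundle, $F$ is its curvature, and $\phi$ takes values in $\mathbb R^d$. The pairing $\wedge$ is defined by $\langle\phi\wedge\chi,X\rangle=\langle X\phi,\chi\rangle$ for $X\in\mathfrak g$, and $\Upsilon'$ is the gradient of a $G$-invariant homogeneous quartic polynomial, which may be zero. For $\phi=0$ these are the Yang--Mills equations. For $G=U(1)$ and $\Upsilon=0$ they are the Maxwell--charged scalar field equations.

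On Minkowski space, global regularity for \eqref{YMH} is due to Eardley and Moncrief \cite{EM82}, and decay of small solutions goes back to \cite{CC81}. See \cite{LS06,Yan16} for the abelian system with nonzero total charge. Chru\'sciel and Shatah \cite{CS97} proved global regularity of Yang--Mills fields on globally hyperbolic spacetimes, but this gives no information about late times.

A black hole changes the problem because it can retain charge. For every $Q\in\mathfrak g$, the \emph{Coulomb field}
\begin{equation}\label{Coulomb}
A=Qr^{-1}dt,\qquad\phi=0
\end{equation}
is a regular stationary solution. For the linear Maxwell equations the charge is conserved and can be subtracted, and the remainder decays \cite{Blu08,ST15}. For \eqref{YMH} the final charge is not known in advance, and it acts on the remainder through a scale-critical term which does not decay in time.

In the non-abelian case there is a second difficulty. The middle components of $F$ no longer satisfy decoupled wave equations, an obstruction discussed by Ghanem \cite{Gha14}. Decay on Schwarzschild was proved by Ghanem and H\"afner \cite{GH16} for small spherically symmetric $SU(2)$ fields within an ansatz that excludes \eqref{Coulomb}. Some smallness is needed, since there are other static solutions \cite{BRZ10,BK16,HH19}. For the abelian system, the basic result is the following.

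\begin{thm}[Van de Moortel \cite{VdM22}]\label{thm:VdM}
On a subextremal Reissner--Nordstr\"om exterior, small, sufficiently decaying, spherically symmetric solutions of the Maxwell--charged scalar field system approach a Coulomb field. The radiation field decays at least like $u^{-1+\eta}$ and the scalar field energy at least like $u^{-3+2\eta}$, where $\eta\to0$ with the final charge.
\end{thm}

These are the rates predicted by Hod and Piran \cite{HP98}, whose conjecture is formulated without any symmetry assumption in \cite[Section 1.2.1]{VdM22}. Outside of symmetry, the preprint \cite{GMA26} states small-data decay and scattering results for the abelian system on Schwarzschild and slowly rotating Kerr. Its approach uses the redshift effect.

At extremality the redshift is absent, and neutral waves exhibit the Aretakis instability \cite{Are11}. Charged waves behave worse. Gajic \cite{Gaj26a,Gaj26b} has proved that, for the linear charged scalar field with any nonzero coupling, already the \emph{first} transversal derivative is generically unbounded along the extremal horizon. A nonlinear stability proof should therefore not rely on bounding this derivative.

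Angelopoulos and Unger \cite{AU25} found a scheme with this property for neutral semilinear waves on extremal Reissner--Nordstr\"om. They propagate weighted energies only for $p\le2-\delta$, let the top order energies grow, and close with $L^1L^\infty$ and $L^2L^\infty$ estimates. They suggest that such a scheme should be compatible with charged fields, but do not treat a gauge theory. We use their idea to prove the following.

\begin{thm}\label{thm:rough}
On every Reissner--Nordstr\"om exterior with $|e|\le M$, small characteristic data for \eqref{YMH}, with no symmetry assumption, give rise to a global solution which approaches a Coulomb field at a polynomial rate. The smallness threshold and the decay estimates are uniform in $e$.
\end{thm}

Once stability is known, the rates can be improved.

\begin{thm}\label{thm:rough2}
Let $\eta>0$. If the data are sufficiently small in a stronger norm, then $r\phi$ decays at least like $\tau^{-1+\eta}$, and the energy of the radiating part of the solution at least like $\tau^{-3+2\eta}$. Here $\tau$ is retarded time near $\mathcal I^+$ and advanced time near $\mathcal H^+$.
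\end{thm}

Both statements are made precise in Theorem~\ref{thm:main}. To our knowledge, Theorem~\ref{thm:rough} is the first decay result for non-abelian Yang--Mills fields on a black hole without symmetry, including on Schwarzschild. It also appears to be the first such result for the nonlinear Maxwell--charged scalar field system on an extremal black hole. Theorem~\ref{thm:rough2} gives the two upper bounds of Theorem~\ref{thm:VdM} without symmetry, for every gauge group, and up to extremality.

\begin{rk}
When $\Upsilon=0$, a real solution of the linear wave equation times a fixed vector solves \eqref{YMH} with $A=0$. Such solutions generically decay exactly like $\tau^{-1}$ along the extremal horizon \cite{AAG20}. The exponent $-1$ in Theorem~\ref{thm:rough2} therefore cannot be lowered.
\end{rk}

\subsection{Overview of the proof}

\subsubsection{Reduction to charged waves with strong null forms}

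We use conformal invariance to pass to the metric $-4V\,du\,dv+g_{S^2}$. In terms of the tortoise coordinate $x=v-u$, we have $V\les\jx^{-2}$ at both ends, uniformly in $e$. This lets us treat $\mathcal H^+$ exactly like $\mathcal I^+$. At extremality the two ends are actually isometric \cite{CT84}.

On each symmetry sphere we impose the Coulomb gauge. The spherical mean of $A$ then defines a connection $\bar D$ on the $(u,v)$-plane. This connection carries the long-range part of the field. We never fix its gauge or estimate its coefficients, and use only its curvature. The rest of $A$ is determined by elliptic equations on the spheres.

Let $\rho$ and $\sigma$ be the rescaled middle components of $F$, and let $Q$ be the spherical mean of $\rho$. Let $\Psi$ consist of $r\phi$ and the mean-free parts of $\rho$ and $\sigma$. We show that, schematically,
\begin{equation}\label{schematic}
\Du\Dv\Psi-V(\Delta-\mathbf W)\Psi=VQ\Psi+\Du\Psi\cdot\Dv\Psi+V(\nabla^{\le1}\Psi)^2 ,
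\end{equation}
where $\mathbf W$ is an explicit potential. This is a nonlinear, gauge covariant form of the Fackerell--Ipser equation \cite{FI72}; compare \cite{Pas19} for the abelian Born--Infeld system. The important point is that $VQ\Psi$ is the \emph{only} linear term on the right. A general linear term of the same size could not be absorbed by our estimates at the photon sphere. This one enters the energy identities paired with derivatives which the Morawetz estimate does control.

\subsubsection{The energy hierarchy and the bootstrap assumptions}

The quadratic terms in \eqref{schematic} have no factor $r^{-1}$ to spare at $\mathcal I^+$. They have, at both ends, the structure which \cite{AU25} handles at the extremal horizon. Accordingly, we use the $r^p$ estimates of Dafermos and Rodnianski \cite{DR10} and their horizon analogue \cite{Are11,AAG20}, with weight $|x|^p$ and only for $p=\delta$ and $p=2-\delta$. We avoid $p=0$, where the charge term is borderline.

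The master energy $\X_{\beta,s}$ has $s$ angular derivatives and weights $\tau^\beta(\jx/\tau)^p$. We propagate
\[
\X_{-\delta,6}+\X_{1-\delta,5}+\X_{2-\delta,4}\les\ve_0^2 .
\]
At top order this allows the $p=2-\delta$ energy to grow like $\tau^2$. The bootstrap assumptions are a low order bound for $\Psi$ and $Q$, and one weighted $L^2L^\infty$ bound for null derivatives, of the kind used in \cite{DHRT22,AU25}. Under these assumptions, the nonlinear errors at each level are bounded by a small multiple of the energy at the same level.

In this argument we use neither the redshift nor any commutator other than angular derivatives. The resulting bound for transversal derivatives on the extremal horizon is $v^{1/2+\delta}$, which leaves room for the instability of \cite{Gaj26b}.

\subsection{Comments on other settings}

Smallness of the data includes smallness of the gauge field charge. We do not address large Coulomb fields, massive Higgs fields, or coupling to gravity. We prove upper bounds only. In particular, we do not show that the linear instability of \cite{Gaj26b} persists for \eqref{YMH}. On a subextremal horizon we obtain the rate $v^{-3/2+\eta}$, as in \cite{VdM22}, rather than the conjectured $v^{-2+\eta}$.

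\section{Preliminaries}

By scaling we set $M=1$. We fix $\delta\in(0,\frac1{10})$ and write $\jx=(1+x^2)^{1/2}$. Implicit constants may depend on $\delta$, $G$, its representation, and $\Upsilon$. They never depend on $e$.

\subsection{The Reissner--Nordstr\"om background}

Let $\Omega^2=1-2r^{-1}+e^2r^{-2}$, with roots $r_\pm=1\pm\sqrt{1-e^2}$. Let $\kappa=\frac12\partial_r\Omega^2(r_+)\ge0$ be the surface gravity. The photon sphere is at $r_0=\frac12(3+\sqrt{9-8e^2})\in[2,3]$. Define $x$ by $dx/dr=\Omega^{-2}$ and $x(r_0)=0$, and put $t=u+v$, $x=v-u$. Then
\[
g=r^2\hat g,\qquad \hat g=-4V\,du\,dv+g_{S^2},\qquad V\doteq r^{-2}\Omega^2 .
\]
The horizon $\mathcal H^+$ is at $u=\infty$ and $\mathcal I^+$ is at $v=\infty$. Set
\[
W\doteq 2r^{-1}-2e^2r^{-2},\qquad h\doteq r^{-3}(r^2-3r+2e^2).
\]
Then $xh\ge0$ and, with primes denoting $d/dx$,
\begin{equation}\label{bg}
V'=-2hV,\qquad h'=(3W-1)V,\qquad W'=(4e^2r^{-1}-2)V,\qquad|W'|\le2V.
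\end{equation}
The potentials that we shall meet are
\begin{equation}\label{U}
U=V(\lambda+\theta W),\qquad\lambda=\ell(\ell+1),\quad\ell\in\mathbb N_0,\quad\theta\in\{0,1\},\quad(\lambda,\theta)\ne(0,0).
\end{equation}

\begin{lem}\label{lem:bg}
There are $R\ge3$ and $c>0$ such that the following hold uniformly in $e,\lambda,\theta$.
\begin{enumerate}
\item[(i)] $V\les\jx^{-2}$ and $0<VW\les\jx^{-3}$. On bounded $x$-intervals, $V\sim1$ and $U\sim1+\lambda$.
\item[(ii)] $V$ decreases away from $x=0$, and $V(x-y)\les\exp(-c\kappa y)V(x)$ for $x\le0\le y$.
\item[(iii)] For $|x|\ge R-1$, we have $-xV'\ge(2-\frac\delta2)V$ and $-xU'\ge(2-\frac\delta2)U$.
\item[(iv)] $U$ has exactly one critical point $x_U$, and $|x_U|<R-1$. We have $-(x-x_U)U'\ge0$ everywhere, and $-(x-x_U)U'\gtrsim(x-x_U)^2U$ on bounded intervals.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Omega^2(r_0)\ge\frac14$ and $|h|\les1$, so $V\sim1$ on bounded intervals. Since $r\Omega\le r-1$, we have $2V^{1/2}\le W\le2$. Thus $U\sim1+\lambda$ there.

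As $\Omega^2$ increases with $r$, we have $r\ge x/4$ for $x\ge0$ and $|x|\Omega^2\le r_0-r\le2$ for $x\le0$. Let $Y=V^{-1/2}$. Then
\[
Y'=hY=2\Omega-\frac{r-1}{r\Omega}.
\]
Hence for each $\eta\in(0,1)$ there is an $R_\eta$, independent of $e$, with $\sgn(x)Y'\ge1-\eta$ for $|x|\ge R_\eta$. This proves $V\les\jx^{-2}$. In the same region $(1/h)'=(1-3W)(Y')^{-2}\le(1-\eta)^{-2}$. Since $1/h=Y/Y'$ is bounded at $\pm R_\eta$, we get $|1/h|\le C_\eta+(1-\eta)^{-2}|x|$. Therefore $-xV'/V=2xh\ge2-\delta/4$ for large $|x|$.

For $x\ge0$ we have $W'\le0$. For $x\le0$, $W'$ is negative only if $r>2e^2$, and then $W\ge1/r\ge\frac13$. Thus $xW'/W\le6|x|V\les\jx^{-1}$, and (iii) follows.

In the variable $z=1/r\in(0,1/r_+)$,
\[
U=z^2(1-r_+z)(1-r_-z)\big(\lambda+2\theta z(1-e^2z)\big).
\]
The last three factors are positive and concave, so $\partial_z^2\log U\le-2z^{-2}\le-2$. With $z'=-V$ and (iii), this gives (iv).

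Write $-h=r^{-3}(r_0-r)(r-r_1)$, where $r_1=3-r_0\le1$. Since $\kappa=-h(r_+)\le2(r_+-r_1)$, we have $-h\gtrsim\kappa$ for $x\le-1$. This gives (ii). Finally, $W$ tends to $0$ as $x\to\infty$ and to $2r_+\kappa$ as $x\to-\infty$, with error $O(\jx^{-1})$ by \eqref{bg}. For $x\le0$, (ii) gives $\kappa V(x)\les\kappa\exp(-c\kappa|x|/2)V(x/2)\les\jx^{-3}$. This completes (i).
\end{proof}

\subsection{Angular derivatives and norms}

From now on $\nabla$, $\Delta$, $\dv$, $\curl$, the area form $\epsilon_{ij}$, and all tensor norms refer to the unit sphere. We put $({}^\star\xi)_j=\epsilon_{ij}\xi^i$. The spherical mean of a function $f$ is $\bar f$, and $\Pi f=f-\bar f$. We write $|f|_s$ for the $H^s(S^2)$ norm, which is a function of $(u,v)$. For functions we take $|f|_s=\|(1-\Delta)^{s/2}f\|_{L^2}$. We use the standard Sobolev, product, and Hodge estimates
\begin{gather*}
\|f\|_{L^\infty}\les|f|_2,\qquad|f_1f_2|_s\les\|f_1\|_{L^\infty}|f_2|_s+|f_1|_s\|f_2\|_{L^\infty},\\
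|\xi|_{s+1}\les|\dv\xi|_s+|\curl\xi|_s\quad\text{for one-forms }\xi.
\end{gather*}
Let $B$ be the restriction of $A$ to the spheres and let $\sD=\nabla+B$. The gauge invariant Sobolev norms are $\|f\|_s^2\doteq\sum_{j\le s}\int_{S^2}|\sD^jf|^2$.

\subsection{The Yang--Mills--Higgs system in double null form}

Set
\[
\psi=r\phi,\qquad\alpha_i=F_{vi},\qquad\ua_i=F_{ui},\qquad F_{uv}=2V\rho,\qquad F_{ij}=\sigma\epsilon_{ij}.
\]
The Coulomb field \eqref{Coulomb} has $\rho=Q$, and its other components vanish. With respect to $\hat g$, the system \eqref{YMH} reads $D^\mu F_{\mu\nu}=\psi\wedge D_\nu\psi$ and $D^\mu D_\mu\psi-W\psi=\Upsilon'(\psi)$. The first equation and the Bianchi identity give
\begin{gather}
\sD^i\alpha_i=-D_v\rho-\psi\wedge D_v\psi,\qquad\epsilon^{ij}\sD_i\alpha_j=D_v\sigma,\label{null1}\\
D_u\alpha=V\big({-}\sD\rho+{}^\star\sD\sigma-\psi\wedge\sD\psi\big).\label{null2}
\end{gather}
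Each equation has a \emph{conjugate}, obtained by the exchange $u\leftrightarrow v$, $\alpha\leftrightarrow\ua$, $\rho\to-\rho$. The same is true of the estimates below, and we usually state only one of each pair.

\begin{lem}\label{lem:wave}
Let $\mathcal P=\frac12(D_uD_v+D_vD_u)-V\sD^i\sD_i$. Then
\begin{align*}
\mathcal P\psi+VW\psi&=-V\Upsilon'(\psi),\\
\mathcal P\rho&=-[\ua^i,\alpha_i]-D_u\psi\wedge D_v\psi-V\psi\wedge\rho\psi,\\
\mathcal P\sigma&=\epsilon^{ij}[\ua_i,\alpha_j]-V\epsilon^{ij}\sD_i\psi\wedge\sD_j\psi-V\psi\wedge\sigma\psi.
\end{align*}
\end{lem}

\begin{proof}
The first line is the Higgs equation. We have $[D_u,D_v]=2V\rho$, $[D_u,\sD_i]=\ua_i$, and $\epsilon^{ij}\sD_i\sD_j=\sigma$. In particular, $\mathcal P=D_uD_v-V\rho-V\sD^i\sD_i$. Applying $D_u$ to \eqref{null1} and using \eqref{null2}, we find
\begin{align*}
D_uD_v\rho&=V\sD^i\sD_i\rho-[\ua^i,\alpha_i]-D_u\psi\wedge D_v\psi-\psi\wedge(D_uD_v\psi-V\sD^i\sD_i\psi),\\
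D_uD_v\sigma&=V\sD^i\sD_i\sigma+V[\rho,\sigma]+\epsilon^{ij}[\ua_i,\alpha_j]-V\epsilon^{ij}\sD_i\psi\wedge\sD_j\psi-V\psi\wedge\sigma\psi.
\end{align*}
It remains to use the Higgs equation and the identities $\psi\wedge\psi=\psi\wedge\Upsilon'(\psi)=0$, which follow from $G$-invariance.
\end{proof}

\subsection{The Coulomb gauge on the symmetry spheres}

Let $\mathcal D=\{u\ge1,\ v\ge1\}\times S^2$ and $\mathcal D^{t_f}=\mathcal D\cap\{t\le t_f\}$. The next lemma is a version with parameters of Uhlenbeck's gauge fixing theorem \cite{Uhl82}.

\begin{lem}\label{lem:gauge}
There is an $\ve_1>0$ with the following property. If $A$ is smooth and $|\sigma|\le\ve_1$ on $\mathcal D^{t_f}$, then there is a smooth gauge in which, on every sphere,
\begin{equation}\label{Best}
\dv B=0,\qquad\|B\|_{L^\infty}\les\|\sigma\|_{L^\infty},\qquad|B|_{s+1}+|\sigma|_s\les|\Pi\sigma|_s\quad(0\le s\le7).
\end{equation}
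It is unique up to gauge transformations depending only on $(u,v)$. On a sphere with $\|\sigma\|_7\le1$, we have $\|f\|_s\sim|f|_s$ for $s\le7$.
\end{lem}

\begin{proof}
First consider one sphere, and let $\eta=\|\sigma\|_{L^\infty}$. In the radial gauges centered at the two poles, $|B|\les\eta$ on two overlapping caps. The transition function has gradient $O(\eta)$. After a constant rotation it therefore equals $\exp\xi$ with $|\xi|+|\nabla\xi|\les\eta$. Cutting off $\xi$ gives a global gauge with $|B|\les\eta$. Now apply the implicit function theorem to
\[
\dv\big(S^{-1}BS+S^{-1}\nabla S\big)=0,\qquad S=\exp\xi,\quad\xi\in W^{1,4},\quad\bar\xi=0.
\]
The linearization at $(\xi,B)=(0,0)$ is $\Delta$. We obtain a gauge with $\dv B=0$ and $\|B\|_{L^4}\les\eta$, which is smooth by elliptic regularity.

Suppose $B$ and $\tilde B$ are divergence free, small in $L^4$, and related by $S$. Viewing $G$ as a matrix group, we have $\Delta S=\dv((S-\bar S)\tilde B-B(S-\bar S))$. Hence $\|\nabla S\|_{L^2}\les(\|B\|_{L^4}+\|\tilde B\|_{L^4})\|\nabla S\|_{L^2}$, and $S$ is constant.

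At the Coulomb representative, the linearized operator $\xi\mapsto\Delta\xi+\dv[B,\xi]$ is coercive on mean-free functions. It is therefore invertible on them in every Sobolev space, and the implicit function theorem extends the gauge smoothly to nearby $(u,v)$. By uniqueness, two such local gauges differ by a smooth function of $(u,v)$. These functions define a principal $G$-bundle over a triangle. That bundle is trivial, which gives a global gauge.

Finally, $\curl B=\Pi\sigma-\Pi[B_1,B_2]$ and $\bar\sigma=\overline{[B_1,B_2]}$. Elliptic estimates give first $|B|_1\les\eta$ and then $\|B\|_{L^\infty}\les\|B\|_{W^{1,4}}\les\eta$. Since $|[B_1,B_2]|_s\les\eta|B|_s$, the rest of \eqref{Best} follows. The equivalence of norms is proved by induction. If it holds at order $s$, then $|B|_{s+1}+\|B\|_{L^\infty}\les1$. Multiplication by $B$ is then bounded on $H^s$, which gives the equivalence at order $s+1$.
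\end{proof}

In this gauge we define
\[
\Du=\partial_u+\bar A_u,\quad\Dv=\partial_v+\bar A_v,\quad a_u=\Pi A_u,\quad a_v=\Pi A_v,\qquad Q=\bar\rho,\quad\Psi=(\psi,\Pi\rho,\Pi\sigma).
\]
The operators $\Du$, $\Dv$, and $Q$ commute with $\nabla$ and $\Pi$, and $\bar D$ is compatible with every $H^s$ inner product. All norms below are invariant under the residual gauge freedom. With $\mathbf W\Psi=(W\psi,0,0)$, we \emph{define} $N_\pm$ by
\begin{equation}\label{reduced}
\begin{aligned}
\Du\Dv\Psi-V(\Delta-\mathbf W)\Psi&=VQ\Psi+N_+,\\
\Dv\Du\Psi-V(\Delta-\mathbf W)\Psi&=-VQ\Psi+N_-.
\end{aligned}
\end{equation}

\section{Precise statement of the main theorem}

\subsection{Definitions and notation}

\subsubsection{Foliations and regions}

Let $\tau=\min(u,v)$ and $\tau_+=\max(u,v)=\tau+|x|$. On $\mathcal D$ we have $\jx\le\tau_+$. The initial hypersurface is $\Sigma=\{\tau=1\}$, a pair of null cones reaching $\mathcal H^+$ and $\mathcal I^+$. Put $\Xi_v=(\alpha,D_v\psi)$, $\Xi_u=(\ua,D_u\psi)$, and
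\[
(L,\uL,\Xi,\underline\Xi)\doteq\begin{cases}(\Dv,\Du,\Xi_v,\Xi_u)&\text{if }x\ge0,\\(\Du,\Dv,\Xi_u,\Xi_v)&\text{if }x<0.\end{cases}
\]
Thus $L$ is tangent to the level sets of $\tau$, and $V^{-1}L$ is the regular derivative transversal to $\mathcal H^+$ and to $\mathcal I^+$. Integrals over level sets of $\tau$ or $\tau_+$ are taken with respect to $dx$. Double integrals are taken with respect to $du\,dv$, which equals $d\tau\,dx=d\tau_+\,dx=d\tau\,d\tau_+$ on each side of $x=0$. Integrals and suprema are restricted to $\mathcal D^{t_f}$ whenever $t_f$ has been fixed.

\subsubsection{Definitions of energies}

We define the flux and bulk densities
\begin{gather*}
Z_s=V|\Psi|_{s+1}^2+\jx^{-2}|\Psi|_s^2,\qquad\E_{p,s}=\jx^p|L\Psi|_s^2+Z_s,\qquad\uE_{p,s}=|\uL\Psi|_s^2+\jx^pZ_s,\\
\widetilde\M_{p,s}=\jx^{-1-\delta}|\uL\Psi|_s^2+\jx^{p-1}\big(|L\Psi|_s^2+Z_s\big),\qquad\M_{p,s}=\one_{|x|\ge2R}\widetilde\M_{p,s}+\widetilde\M_{p,s-1}.
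\end{gather*}
The density $\M_{p,s}$ loses one derivative in $\{|x|\le2R\}$ because of trapping, but it still controls $\jx^{p-3}|\Psi|_s^2$ everywhere. The time-weighted energies and the master energy are
\begin{gather*}
X^\gamma_{p,s}=\sup_y\int_{\tau=y}\tau^\gamma\E_{p,s}+\sup_y\int_{\tau_+=y}\tau^\gamma\uE_{p,s}+\iint\tau^\gamma\M_{p,s},\\
\X_{\beta,s}=X^{\beta-\delta}_{\delta,s}+X^{\beta-2+\delta}_{2-\delta,s}.
\end{gather*}
We also define a gauge invariant energy, which vanishes on Coulomb fields:
\[
E(y)=\int_{\tau=y}\Big(\|\Xi\|_0^2+V\big(\|\psi\|_1^2+\|\sigma\|_0^2+\|\sD\rho\|_0^2\big)\Big).
\]

\subsubsection{Local existence and the initial data norm}

A \emph{characteristic data set} $\mathbf d$ consists of a smooth connection and a smooth field $\psi$ on each cone of $\Sigma$, agreeing on the common sphere, together with the value of $\rho$ on that sphere. These are freely specifiable. The first equation in \eqref{null1} and its conjugate then determine $\rho$ on $\Sigma$. Let $D_\Sigma$ denote $D_v$ on $\{u=1\}$ and $D_u$ on $\{v=1\}$. We define
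\begin{gather*}
\|\mathbf d\|_\star^2=\int_\Sigma\jx^{2-\delta}\|\Xi\|_7^2+\sup_\Sigma\big(\|\psi\|_7^2+\|\rho\|_7^2+\|\sigma\|_7^2\big),\qquad K=\sup_\Sigma V^{-1}\|\Xi\|_3,\\
\|\mathbf d\|_\sharp^2=\|\mathbf d\|_\star^2+K^2+\int_\Sigma\jx^{1-\delta}\|D_\Sigma(V^{-1}\Xi)\|_3^2 .
\end{gather*}
These quantities are gauge invariant. They are finite if the data are smooth in $1/r$ up to $\mathcal H^+$ and $\mathcal I^+$.

We use the standard local theory in the following form.

\begin{prop}\label{prop:local}
For every data set there is a maximal $t_*\in(2,\infty]$ and a smooth solution on $\mathcal D\cap\{t<t_*\}$ inducing the data, unique up to gauge. If $t_*<\infty$, then $(F,\phi,D\phi)$ is unbounded.

Suppose that $t_*=\infty$, that the data are smooth up to $\mathcal H^+$, and that $(F,\phi,D\phi)$ is bounded on each set $\{v\le v_0\}$ in a frame regular at $\mathcal H^+$. Then the solution extends smoothly to $\mathcal H^+$ in a suitable gauge.
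\end{prop}

Local existence follows from Rendall's reduction of the characteristic problem to a Cauchy problem \cite{Ren90}; for the latter see \cite{EM82,CS97}. The other assertions are the usual continuation principle. In a temporal gauge, $(A,F,\phi,D\phi)$ solves a semilinear symmetric hyperbolic system, so it stays smooth while it stays bounded. Moreover, $A$ is bounded if $F$ is, because its time derivative is a component of $F$.

\subsection{Statement of the main theorem}

\begin{thm}\label{thm:main}
Let $\delta\in(0,\frac1{10})$. There are $\ve_{\rm stab}>0$ and $C>0$, depending only on $\delta$, $G$, its representation, and $\Upsilon$, such that the following holds for every $|e|\le M=1$. Let $\|\mathbf d\|_\star\le\ve_0\le\ve_{\rm stab}$.
\begin{enumerate}
\item[(i)] The solution of \eqref{YMH} exists and is smooth on $\mathcal D$. Lemma~\ref{lem:gauge} applies on every $\mathcal D^{t_f}$, and
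\begin{equation}\label{main-X}
\X_{-\delta,6}+\X_{1-\delta,5}+\X_{2-\delta,4}\le C\ve_0^2.
\end{equation}
We have $E(y)\le C\ve_0^2y^{-2+2\delta}$, and there is an adjoint orbit $\mathcal O\subset\mathfrak g$, the final charge, such that
\begin{equation}\label{main-pw}
|\psi|+|\sD\psi|+|\sigma|+|\sD\rho|+\dist(\rho,\mathcal O)\le C\ve_0\min(\jx,\tau)^{1/2}\tau^{-1+2\delta}.
\end{equation}
\item[(ii)] If $K<\infty$, then
\begin{equation}\label{main-tr}
|\underline\Xi|\le C(K+\ve_0)\tau^{-1+\delta},\qquad V^{-1}|\Xi|\le C(K+\ve_0)\frac{\tau^{1/2+\delta}}{1+\kappa\tau\one_{x<0}}.
\end{equation}
If, in addition, the data are smooth up to $\mathcal H^+$, then so is the solution in a suitable gauge.
\item[(iii)] If $\|\mathbf d\|_\sharp\le\ve_0$, then $E(y)\le C\ve_0^2y^{-3+5\delta}$, $V^{-1}\|\Xi\|_0\le C\ve_0\tau^{3\delta}$, and
\begin{equation}\label{main-sharp}
|\psi|+|\sigma|+\dist(\rho,\mathcal O)\le C\ve_0\min(\jx,\tau)^{1/2}\tau^{-3/2+3\delta}.
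\end{equation}
If $\kappa>0$, the left side of \eqref{main-sharp} is at most $C_\kappa\ve_0v^{-3/2+3\delta}$ on $\{x\le0\}$.
\end{enumerate}
\end{thm}

The proof also gives $\dist(Q(1,1),\mathcal O)\les\ve_0^2$, so the final charge is nonzero for an open set of data.

\section{A priori energy estimates}

In this section we regard \eqref{reduced} as a linear system with inhomogeneities $N_\pm$. As in \cite{DHRT22}, we construct currents whose fluxes and bulk terms are coercive pointwise in $(u,v)$.

\subsection{Conventions and notation}

Let $\varphi$ be the projection of one of the three entries of $\Psi$ to the eigenspace $-\Delta=\lambda$. In this section $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(S^2)$, and the projections of $N_\pm$ are again called $N_\pm$. Then
\[
\Du\Dv\varphi+U\varphi=H_+,\qquad\Dv\Du\varphi+U\varphi=H_-,\qquad H_\pm=\pm VQ\varphi+N_\pm,
\]
with $U$ as in \eqref{U}. The case $(\lambda,\theta)=(0,0)$ does not occur, since $\Pi\rho$ and $\Pi\sigma$ have zero mean. Put
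\[
n=|\varphi|^2,\qquad Z=(\lambda V+\jx^{-2})n,\qquad\bar D_t=\tfrac12(\Dv+\Du),\qquad\bar D_x=\tfrac12(\Dv-\Du).
\]
A current is a pair $J=(J^u,J^v)$, and $\Div J=\partial_uJ^u+\partial_vJ^v$. For a function $f(x)$, let
\[
J_+[f]=(f|\Dv\varphi|^2,\ fUn),\qquad J_-[f]=(fUn,\ f|\Du\varphi|^2),\qquad J_0[f]=(f\partial_vn,\ f'n).
\]
Direct computation gives
\begin{align}
\Div J_+[f]+f'|\Dv\varphi|^2-(fU)'n&=2f\langle H_+,\Dv\varphi\rangle,\label{idp}\\
\Div J_-[f]-f'|\Du\varphi|^2+(fU)'n&=2f\langle H_-,\Du\varphi\rangle,\label{idm}\\
\Div J_0[f]+2f\big(|\bar D_x\varphi|^2-|\bar D_t\varphi|^2+Un\big)-f''n&=f\langle N_++N_-,\varphi\rangle.\label{id0}
\end{align}
In an identity of this type, the terms on the left other than $\Div J$ are called the \emph{bulk} of $J$.

\subsection{The $T$-energy estimate}

Let $b=-\eta x/(1+x^2)$ and
\[
J_T=J_+[1]+J_-[1]+\big(\partial_v(bn),\ -\partial_u(bn)\big).
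\]
The last current is divergence free, so $J_T$ has no bulk. For a small fixed $\eta$, Lemma~\ref{lem:bg}(i) gives $U+b'-2b^2\gtrsim\lambda V+\jx^{-2}$. By Young's inequality,
\begin{equation}\label{Tflux}
J_T^u\sim|\Dv\varphi|^2+Z,\qquad J_T^v\sim|\Du\varphi|^2+Z.
\end{equation}
The charge contributes $4V\langle Q\varphi,\bar D_x\varphi\rangle$ to the right side of the identity for $J_T$. Note that $\bar D_t\varphi$ does not appear.

\subsection{Integrated local energy decay}

We use a slowly varying multiplier in the manner of Blue and Sterbenz \cite{BS06}. Let $w\ge0$ be smooth and equal to $|x-R-2|$ outside $I=[R+1,R+3]$. For a new parameter $\eta\in(0,1)$ set
\[
m=(1+\eta w)^{-1-\delta},\qquad f(x)=\int_{x_U}^xm.
\]
By \eqref{idp}--\eqref{id0}, the current $J_1=J_+[f]-J_-[f]+J_0[m]+(m'n,-m'n)$ has bulk
\begin{multline*}
4m|\bar D_x\varphi|^2+4m'\langle\varphi,\bar D_x\varphi\rangle+(m''-2fU')n\\
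=m\big|2\bar D_x\varphi+(\log m)'\varphi\big|^2+\big(m(\log m)''-2fU'\big)n.
\end{multline*}
By Lemma~\ref{lem:bg}, $-fU'\ge0$ everywhere, and $-fU'\gtrsim1$ on $I$ uniformly in $\eta$. On $I$ we have $|m(\log m)''|\les\eta$. Outside $I$ we have $(\log m)''=(1+\delta)\eta^2(1+\eta w)^{-2}$. We fix $\eta$ small. Since $|(\log m)'|\les\jx^{-1}$, the bulk is then bounded below by a multiple of
\[
\jx^{-1-\delta}|\bar D_x\varphi|^2+\jx^{-3-\delta}n+\one_{|x|\le3R}f^2Un.
\]
For the last term we used Lemma~\ref{lem:bg}(iv) and $|f|\sim|x-x_U|$ on $\{|x|\le3R\}$.

Next, let $\chi_0\ge0$ be a cutoff equal to $1$ on $\{|x|\le2R\}$ and supported in $\{|x|\le3R\}$. Put
\[
J_M=J_1-\eta'J_0\big[\chi_0\big(f^2+(1+\lambda)^{-1}\big)\big].
\]
For small fixed $\eta'>0$, \eqref{id0} shows that the bulk of $J_M$ controls
\begin{equation}\label{Mor}
\jx^{-1-\delta}|\bar D_x\varphi|^2+\jx^{-3-\delta}n+\one_{|x|\le2R}\Big(f^2Un+\big(f^2+(1+\lambda)^{-1}\big)|\bar D_t\varphi|^2\Big).
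\end{equation}
Since $f$ is bounded, $|J_M^u|\les J_T^u$ and $|J_M^v|\les J_T^v$. The charge contributes $4fV\langle Q\varphi,\bar D_t\varphi\rangle$ to the right side.

\subsection{The $\mathcal H^+$- and $\mathcal I^+$-localized hierarchies}\label{sec:rp}

Let $p\in[\delta,2-\delta]$ and $\mu=\frac12p(2-p)$. Let $\chi$ be a nondecreasing cutoff with $\chi=0$ for $x\le R$ and $\chi=1$ for $x\ge2R$. The current
\begin{equation}\label{JI}
J_{\mathcal I}=J_+[\chi x^p]+(0,\ \mu\chi x^{p-2}n)
\end{equation}
has nonnegative components. Its bulk is
\begin{multline*}
\chi\Big(px^{p-1}|\Dv\varphi|^2-2\mu x^{p-2}\langle\varphi,\Dv\varphi\rangle+\mu(2-p)x^{p-3}n-(x^pU)'n\Big)\\
+\chi'\big(x^p|\Dv\varphi|^2-x^pUn-\mu x^{p-2}n\big).
\end{multline*}
The first three terms form a positive definite quadratic form, because $\mu<p(2-p)$. By Lemma~\ref{lem:bg}(iii), $-(x^pU)'\ge\frac\delta2x^{p-1}U$. The bulk is therefore at least
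\begin{equation}\label{rp}
c\chi x^{p-1}\big(|\Dv\varphi|^2+Z\big)-C\one_{R\le x\le2R}(1+\lambda)n.
\end{equation}
The charge contributes $2\chi x^pV\langle Q\varphi,\Dv\varphi\rangle$. Since Lemma~\ref{lem:bg}(iii) holds at both ends, the conjugate construction gives a current $J_{\mathcal H}$, supported in $\{x\le-R\}$, with the conjugate properties.

\begin{prop}\label{prop:apriori}
Suppose that $\sup|Q|$ is sufficiently small on $\mathcal D^{t_f}$. For $p\in[\delta,2-\delta]$, $s\ge1$, and $|\gamma|\le3$,
\begin{equation}\label{apriori}
X^\gamma_{p,s}\les\int_\Sigma\E_{p,s}+\max(\gamma,0)\iint\tau^{\gamma-1}\E_{p,s}+\mathbb E^\gamma_{p,s},
\end{equation}
where
\[
\mathbb E^\gamma_{p,s}=\iint\tau^\gamma\big(|N_+|_s+|N_-|_s\big)\Theta_{p,s},\qquad\Theta_{p,s}=\jx^p|L\Psi|_s+|\uL\Psi|_s+\jx^{-1}|\Psi|_s.
\]
\end{prop}

\begin{proof}
Let $J=C_2J_T+C_1J_M+J_{\mathcal I}+J_{\mathcal H}$. Since $|f|\gtrsim1$ on $\{R\le|x|\le2R\}$, we can choose $C_1$ so that \eqref{Mor} absorbs the negative term in \eqref{rp} and its conjugate. By \eqref{Tflux}, we can then choose $C_2$ so that
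\[
(J^u,J^v)\sim\big(\jx^p|L\varphi|^2+Z,\ |\uL\varphi|^2+\jx^pZ\big)\quad\text{for }x\ge0,
\]
with the two entries exchanged for $x<0$. Using $|\bar D_t\varphi|\le|L\varphi|+|\bar D_x\varphi|$ for $|x|\ge2R$, we see that the bulk of $J$ controls
\begin{multline*}
\jx^{-1-\delta}\Big(|\bar D_x\varphi|^2+\big(f^2+(1+\lambda)^{-1}\big)|\bar D_t\varphi|^2\Big)+\jx^{p-3}n\\
+\one_{|x|\ge R}|x|^{p-1}\big(|L\varphi|^2+Z\big).
\end{multline*}
The sum of the charge terms is bounded by
\[
C|Q|\jx^{-2}|\varphi|\big(|\bar D_x\varphi|+|f||\bar D_t\varphi|+\one_{|x|\ge R}|x|^p|L\varphi|\big).
\]
As $p\ge\delta$, this is at most $C|Q|$ times the bulk, and we absorb it.

All constants so far are independent of $\lambda$ and $\theta$. We multiply by $(1+\lambda)^s$, sum over modes, and call the resulting current $J$ again. Then
\[
\Div J+c\M_{p,s}\le C\big(|N_+|_s+|N_-|_s\big)\Theta_{p,s}.
\]
Multiply by $\tau^\gamma$ and integrate over $\mathcal D^{t_f}\cap\{u\le y\}$ and over $\mathcal D^{t_f}\cap\{v\le y\}$. The boundary term on $\{t=t_f\}$ is nonnegative. Differentiating the weight produces $\gamma\tau^{\gamma-1}(\one_{x>0}J^u+\one_{x<0}J^v)$, and the bracket is comparable to $\E_{p,s}$. Taking the supremum over $y$ proves \eqref{apriori}.
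\end{proof}

\section{The main estimates}

\subsection{The bootstrap assumptions}

Given $t_f$, define
\[
k(y)=\sup_{v=y}\tau^{-\delta/2}|\Dv\Psi|_2+\sup_{u=y}\tau^{-\delta/2}|\Du\Psi|_2+\sup_{\tau=y,\ |x|\le2R}\tau^{-\delta/2}|\Psi|_3,
\]
where the supremum of the empty set is zero. Thus
\begin{equation}\label{kuse}
|L\Psi|_2\le\tau^{\delta/2}k(\tau_+),\qquad|\uL\Psi|_2+\one_{|x|\le2R}|\Psi|_3\le\tau^{\delta/2}k(\tau).
\end{equation}

\begin{defn}
Let $\ve=\ve_0^{1/2}$. The bootstrap set $\mathfrak B$ consists of those $t_f\in(2,t_*)$ for which $|\sigma|\le\ve$ on $\mathcal D^{t_f}$ and, in the gauge of Lemma~\ref{lem:gauge},
\begin{equation}\label{boot}
\sup_{\mathcal D^{t_f}}\big(|\Psi|_3+|Q|\big)\le\ve,\qquad\int_1^\infty y^{2-\delta}k(y)^2\,dy\le\ve^2.
\end{equation}
\end{defn}

By Cauchy--Schwarz, the $L^2L^\infty$ bound in \eqref{boot} implies the $L^1L^\infty$ bound
\begin{equation}\label{L1}
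\int_y^\infty z^{\delta/2}k(z)\,dz\les\ve y^{-1/2+\delta}.
\end{equation}

\begin{prop}\label{prop:improve}
If $\ve_0$ is sufficiently small and $t_f\in\mathfrak B$, then \eqref{main-X} holds, and the bootstrap assumptions hold with $C\ve_0$ in place of $\ve$.
\end{prop}

This is proved in Section~\ref{sec:complete}. For the rest of the present section, $t_f\in\mathfrak B$ and $\ve_0$ is small.

\subsection{Structure of the nonlinear error terms}

We first recover the remaining components of the solution from $\Psi$.

\begin{lem}\label{lem:elliptic}
For $2\le s\le6$,
\begin{gather}
|\alpha|_{s+1}+|a_v|_{s+1}+|\Dv B|_s+|\Dv\rho|_s+|\Dv\sigma|_s+|D_v\psi|_s\les|\Dv\Psi|_s+|\Psi|_s|\Dv\Psi|_2,\label{ell}\\
|\Xi_v|_0\les|\Dv\Psi|_0,\qquad|\Dv Q|\les|\Psi|_2|\Dv\Psi|_2.\label{DQ}
\end{gather}
On the initial hypersurface,
\begin{equation}\label{data}
\int_\Sigma\E_{2-\delta,6}+\sup_\Sigma\big(|\Psi|_7^2+|Q|^2\big)\les\ve_0^2,\qquad\sup_\Sigma V^{-1}|L\Psi|_2\les K.
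\end{equation}
\end{lem}

\begin{proof}
By the definition of curvature and $\dv B=0$,
\begin{equation}\label{aeq}
\alpha=\Dv B-\nabla a_v-[B,a_v],\qquad\Delta a_v=-\dv\big(\alpha+[B,a_v]\big).
\end{equation}
Using \eqref{Best}, first with $s=2$ and then in general, we obtain
\begin{equation}\label{aest}
|a_v|_{s+1}+|\Dv B|_s\les|\alpha|_s+|\Psi|_s|\alpha|_2.
\end{equation}
Next, \eqref{null1} can be written as
\begin{equation}\label{hodge}
\begin{aligned}
\dv\alpha+\Dv\rho&=\mathcal R_1\doteq-[B^i,\alpha_i]-[a_v,\rho]-\psi\wedge(\Dv\psi+a_v\psi),\\
\curl\alpha-\Dv\sigma&=\mathcal R_2\doteq-\epsilon^{ij}[B_i,\alpha_j]+[a_v,\sigma].
\end{aligned}
\end{equation}
By \eqref{boot} and \eqref{aest},
\[
|\mathcal R_1|_s+|\mathcal R_2|_s\les\ve\big(|\alpha|_s+|\Dv\psi|_s\big)+|\Psi|_s\big(|\alpha|_2+|\Dv\psi|_2\big).
\]
Applying $\Pi$ to \eqref{hodge} gives $|\alpha|_{s+1}\les|\Dv\Psi|_s+|\mathcal R_1|_s+|\mathcal R_2|_s$. We absorb the $\alpha$ terms, again first for $s=2$. Then \eqref{ell} follows from \eqref{aest} and \eqref{hodge}.

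The coefficients $B,\rho,\sigma,\psi$ are small in $L^\infty$, so the same argument in $L^2$ gives the first bound in \eqref{DQ}. For the second, take the mean of \eqref{hodge}. This gives $\Dv Q=\bar{\mathcal R}_1$, and the term $[a_v,Q]$ has zero mean.

On $\Sigma$ the norms $\|\cdot\|_s$ and $|\cdot|_s$ are equivalent. There, \eqref{aest}, \eqref{hodge}, and $\Dv\psi=D_v\psi-a_v\psi$ give $|\Dv\Psi|_s\les\|\Xi_v\|_{s+1}$. Since $\jx^{-2}$ is integrable, \eqref{data} follows.
\end{proof}

\begin{prop}\label{prop:structure}
For $2\le s\le6$ we have $|N_\pm|_s\les\N_s$, where
\[
\N_s\doteq|\uL\Psi|_2|L\Psi|_s+|L\Psi|_2|\uL\Psi|_s+|L\Psi|_2|\uL\Psi|_2|\Psi|_s+V|\Psi|_3|\Psi|_{s+1}.
\]
\end{prop}

\begin{proof}
Call an expression \emph{admissible} if its $H^s$ norm is $\les\N_s$ for $2\le s\le6$. By \eqref{ell} and the product estimate, the product of a quantity on the left of \eqref{ell} with a conjugate quantity is admissible. So is $V$ times a product of two factors from $B,\psi,\sigma,\nabla\Psi$. Since $|\Psi|_s\N_2\les\N_s$, admissibility is preserved under multiplication by $B,\psi,\rho$, or $\sigma$. In particular, the three right-hand sides in Lemma~\ref{lem:wave} are admissible.

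We claim that $\zeta\doteq\Du a_v+\Dv a_u$ is admissible. Apply $\Du$ to the second equation in \eqref{aeq} and add the conjugate equation:
\begin{equation}\label{zeta}
\Delta\zeta+\dv[B,\zeta]=-\dv\big(\Du\alpha+\Dv\ua+[\Du B,a_v]+[\Dv B,a_u]\big).
\end{equation}
In the sum of \eqref{null2} and its conjugate, the terms $\sD\rho$ cancel. Hence
\[
\Du\alpha+\Dv\ua=2V\big({}^\star\nabla\sigma+{}^\star[B,\sigma]-\psi\wedge\sD\psi\big)-[a_u,\alpha]-[a_v,\ua].
\]
The only linear term, ${}^\star\nabla\sigma$, is divergence free. Since $\bar\zeta=0$, we obtain $|\zeta|_{s+1}\les\N_s+\ve|\zeta|_s+|\Psi|_s|\zeta|_2$. This proves the claim, first for $s=2$ and then in general.

Let $\bar{\mathcal P}=\frac12(\Du\Dv+\Dv\Du)-V\Delta$. For $f\in\{\psi,\rho,\sigma\}$, using $\dv B=0$,
\[
\mathcal Pf-\bar{\mathcal P}f=\tfrac12\zeta f+a_u\Dv f+a_v\Du f+\tfrac12(a_ua_v+a_va_u)f-V\big(2B^i\nabla_if+B^iB_if\big).
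\]
Every term on the right is admissible. Since $\Pi$ commutes with $\bar{\mathcal P}$, Lemma~\ref{lem:wave} shows that $\bar{\mathcal P}\Psi+V\mathbf W\Psi$ is admissible. Finally, the spherical mean of $F_{uv}=2V\rho$ gives
\begin{equation}\label{curv}
[\Du,\Dv]=2VQ-\overline{[a_u,a_v]}.
\end{equation}
Therefore $N_\pm=\bar{\mathcal P}\Psi+V\mathbf W\Psi\mp\frac12\overline{[a_u,a_v]}\,\Psi$, which is admissible.
\end{proof}

\subsection{Pointwise estimates}

\begin{lem}\label{lem:pw}
For $2\le s\le6$ and $-\delta\le\beta\le3$,
\begin{gather}
\int_{\tau=y}\tau_+^{2-\delta}|L\Psi|_s^2\les y^{2-\beta}\X_{\beta,s},\label{flux}\\
|\Psi|_s^2\les\min(\jx,\tau)\,\tau^{\delta-\beta}\big(\ve_0^2+\X_{\beta,s}\big).\label{pw}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from $\tau_+^{2-\delta}\les\tau^{2-\delta}\jx^\delta+\jx^{2-\delta}$. For the second we may assume $x\ge0$, and we write $u=y$. If $x\le2R$, then
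\begin{equation}\label{trace}
|\Psi|_s^2\les\ve_0^2\one_{y\le2}+\int_{\{u=y,\ -1\le x\le2R\}}\big(|\Psi|_s^2+|\Dv\Psi|_s^2\big)\,dv.
\end{equation}
For $y\ge2$ this is the Sobolev inequality on the segment from $x=-1$ to the given point, which lies in $\mathcal D^{t_f}$. For $y\le2$ we integrate from $\{v=1\}$ instead. The integral in \eqref{trace} is $\les y^{\delta-\beta}\X_{\beta,s}$. For larger $x$, we integrate $|L\Psi|_s$ along $\{u=y\}$, using Cauchy--Schwarz, \eqref{flux}, and $\int_0^x(y+x')^{-2+\delta}dx'\les\min(x,y)y^{-2+\delta}$.
\end{proof}

\subsection{$L^2L^\infty$ estimates}

\begin{prop}\label{prop:L2}
We have
\begin{equation}\label{transport}
|\Dv\Psi|_2(u,v)\les|\Dv\Psi|_2(1,v)+\int_1^uV|\Psi|_4(u',v)\,du'
\end{equation}
and
\begin{equation}\label{kest}
\int_1^\infty y^{2-\delta}k(y)^2\,dy\les\ve_0^2+\X_{2-\delta,4}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{reduced} and Proposition~\ref{prop:structure},
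\begin{equation}\label{mixed}
|\Du\Dv\Psi|_2+|\Dv\Du\Psi|_2\les V|\Psi|_4+|\Du\Psi|_2|\Dv\Psi|_2.
\end{equation}
Since $|\Du\Psi|_2\le u^{\delta/2}k(u)$, Gr\"onwall's inequality and \eqref{L1} give \eqref{transport}.

Let $\nu=\tau^{2-2\delta}\jx^{\delta-3}+\jx^{-1-\delta}$, so that $\iint\nu|\Psi|_4^2\les\X_{2-\delta,4}$. For fixed $v$,
\[
\int_1^\infty\tau^{-\delta}\jx^{-4}\nu^{-1}\,du'\les v^{-2+\delta}.
\]
Indeed, for $u'\ge v/2$ we have $\tau\sim v$ and use the first term of $\nu$. For $u'\le v/2$ we have $x\sim v$ and use the second. Since $\tau$ is nondecreasing in $u$, \eqref{transport} and Cauchy--Schwarz now give
\[
v^{2-\delta}\sup_u\tau^{-\delta}|\Dv\Psi|_2^2\les v^{2-\delta}|\Dv\Psi|_2^2(1,v)+\int\nu|\Psi|_4^2\,du'.
\]
Integrating in $v$ and using \eqref{data} controls the first term of $k$. The second is its conjugate. For the third, multiply \eqref{trace} with $s=3$, and its conjugate, by $y^{2-2\delta}$ and integrate in $y$. The result is $\les\ve_0^2+\iint\tau^{2-2\delta}\M_{\delta,4}$.
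\end{proof}

\subsection{Nonlinear error estimates}

\begin{prop}\label{prop:error}
For $2\le s\le6$, $-\delta\le\beta\le3$, and $p\in\{\delta,2-\delta\}$,
\[
\mathbb E^{\beta-p}_{p,s}\les\ve\big(\ve_0^2+\X_{\beta,s}\big).
\]
\end{prop}

\begin{proof}
Write $\gamma=\beta-p$ and $\X=\X_{\beta,s}$. We use Proposition~\ref{prop:structure}.

\textsc{The angular term for $|x|\ge2R$.} Since $p\ge\delta$, Young's inequality gives
\[
V|\Psi|_3|\Psi|_{s+1}\Theta_{p,s}\les\ve\jx^{-1}Z_s^{1/2}\Theta_{p,s}\les\ve\widetilde\M_{p,s}.
\]
This part therefore contributes $\les\ve\X$.

\textsc{Reduction of the other terms.} Let $\N'$ be the rest of $\N_s$. We have $\Theta_{p,s}\les\jx^{p/2}\E_{p,s}^{1/2}+\uE_{p,s}^{1/2}$, and the fluxes in $\X$ give
\[
\iint\tau^\gamma\big(\tau^{-1-\delta}\E_{p,s}+\tau_+^{-1-\delta}\uE_{p,s}\big)\les\X.
\]
Since $\jx\le\tau_+$ and $\max(p,1+\delta)\le2-\delta$,
\[
\tau^\gamma\big(\tau^{1+\delta}\jx^p+\tau_+^{1+\delta}\big)\les\omega\doteq\tau^{\beta-1+2\delta}\tau_+^{2-\delta}.
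\]
By Cauchy--Schwarz, it suffices to show that $\iint\omega(\N')^2\les\ve^2(\ve_0^2+\X)$. There are four terms. In each we use \eqref{kuse}, \eqref{boot}, and $1+3\delta\le2-\delta$.

\textsc{The first null form.} By \eqref{flux},
\[
\iint\omega|\uL\Psi|_2^2|L\Psi|_s^2\les\X\int y^{1+3\delta}k^2\,dy\le\ve^2\X.
\]

\textsc{The second null form.} Since $\beta-1+3\delta\le\beta-\delta$,
\[
\iint\omega|L\Psi|_2^2|\uL\Psi|_s^2\le\int y^{2-\delta}k(y)^2\Big(\int_{\tau_+=y}\tau^{\beta-\delta}|\uL\Psi|_s^2\Big)dy\le\ve^2\X.
\]

\textsc{The cubic term.} By \eqref{pw},
\[
\iint\omega|L\Psi|_2^2|\uL\Psi|_2^2|\Psi|_s^2\les(\ve_0^2+\X)\iint\tau^{5\delta}k(\tau)^2\,\tau_+^{2-\delta}k(\tau_+)^2\les\ve^4(\ve_0^2+\X).
\]

\textsc{The angular term for $|x|\le2R$.} Here $\tau_+\sim\tau$, and we use the flux in place of the degenerate bulk:
\[
\iint_{|x|\le2R}\omega V^2|\Psi|_3^2|\Psi|_{s+1}^2\les\int y^{1+3\delta}k(y)^2\Big(\int_{\tau=y}\tau^{\beta-\delta}Z_s\Big)dy\le\ve^2\X.\qedhere
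\]
\end{proof}

\section{Completing the proof of the main theorem}\label{sec:complete}

\begin{prop}[Master energy hierarchy]\label{prop:master}
Let $t_f\in\mathfrak B$ and let $\ve_0$ be small. Then $\X_{-\delta,6}\les\ve_0^2$. For $2\le s\le5$ and $1-\delta\le\beta\le3$,
\begin{equation}\label{master}
\X_{\beta,s}\les\ve_0^2+\X_{\beta-1,s+1}+\one_{\beta>2-\delta}\iint\tau^{\beta-3+\delta}\E_{2-\delta,s}.
\end{equation}
\end{prop}

\begin{proof}
All energies are finite because $\mathcal D^{t_f}$ is compact. For $\beta=-\delta$ both time exponents are negative. Propositions~\ref{prop:apriori} and~\ref{prop:error} and \eqref{data} then give $\X_{-\delta,6}\les\ve_0^2+\ve\X_{-\delta,6}$, which proves the first claim.

Let $\mathcal T$ denote the last term in \eqref{master}. The same propositions give
\begin{align*}
X^{\beta-2+\delta}_{2-\delta,s}&\les\ve_0^2+\ve\X_{\beta,s}+\mathcal T,\\
X^{\beta-\delta}_{\delta,s}&\les\ve_0^2+\ve\X_{\beta,s}+\iint\tau^{\beta-\delta-1}\E_{\delta,s}.
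\end{align*}
On $\{|x|\le2R\}$ we have $\E_{\delta,s}\les\M_{\delta,s+1}$, so this part of the last integral is $\les\X_{\beta-1,s+1}$. Elsewhere we use $\E_{\delta,s}\le\jx^\delta(|L\Psi|_s^2+Z_s)$. For $\eta\in(0,1)$, separating the cases $\jx\le\eta\tau$ and $\jx\ge\eta\tau$ gives
\[
\tau^{\beta-\delta-1}\jx^\delta\le\eta\,\tau^{\beta-\delta}\jx^{\delta-1}+\eta^{-1}\tau^{\beta-2+\delta}\jx^{1-\delta}.
\]
The part with $|x|\ge2R$ is therefore at most $\eta X^{\beta-\delta}_{\delta,s}+\eta^{-1}X^{\beta-2+\delta}_{2-\delta,s}$. We choose first $\eta$ and then $\ve_0$ small, and absorb.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Apply \eqref{master} with $(\beta,s)=(1-\delta,5)$ and then $(2-\delta,4)$. This gives \eqref{main-X}. By \eqref{kest} and \eqref{pw},
\begin{equation}\label{low}
\int_1^\infty y^{2-\delta}k^2\,dy\les\ve_0^2,\qquad|\Psi|_4\les\ve_0\min(\jx,\tau)^{1/2}\tau^{-1+\delta}.
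\end{equation}
In particular, \eqref{L1} holds with $\ve_0$ in place of $\ve$, and $|\sigma|\les\ve_0$ by \eqref{Best}. Integrating \eqref{DQ} from $\{v=1\}$ gives $|Q|\les\ve_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
\textsc{Global existence.} By Kato's inequality and Sobolev embedding, $|\sigma|\les\ve_0$ on $\Sigma$. By Lemma~\ref{lem:gauge}, $\mathfrak B$ therefore contains all $t_f$ close to $2$. The quantities in the definition of $\mathfrak B$ are continuous in $t_f$ as long as $|\sigma|\le\ve_1$; for the integral this follows from dominated convergence. Proposition~\ref{prop:improve} then gives $\mathfrak B=(2,t_*)$. If $t_*$ were finite, then \eqref{transport}, \eqref{low}, and \eqref{ell} would bound $(F,\phi,D\phi)$, contradicting Proposition~\ref{prop:local}. Hence $t_*=\infty$, and all estimates hold uniformly in $t_f$.

\textsc{The final charge.} Let $[Q]$ be the orbit of $Q$ in the complete metric space $\mathfrak g/G$. It does not depend on the residual gauge. Parallel transport preserves orbits, so the variation of $[Q]$ along a curve is at most the integral of $|\bar DQ|$. Let $\beta=2-\delta$. By \eqref{DQ}, Lemma~\ref{lem:pw}, and \eqref{L1}, the variations of $[Q]$ along $\{\tau=y\}$ and along $\{x=0,\ \tau\ge y\}$ are bounded, respectively, by
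\begin{equation}\label{Qvar}
C\ve_0^2y^{1+\delta-\beta}\qquad\text{and}\qquad C\ve_0^2y^{(\delta-\beta)/2}y^{-1/2+\delta}.
\end{equation}
Thus $[Q]$ converges to an orbit $\mathcal O$ as $\tau\to\infty$, and $\dist(Q,\mathcal O)\les\ve_0^2\tau^{-1+2\delta}$. Together with \eqref{low} and \eqref{Best}, this proves \eqref{main-pw}. By \eqref{ell} and \eqref{Best},
\begin{equation}\label{Ebound}
E(y)\les\int_{\tau=y}\E_{\delta,2}\le y^{\delta-\beta}\X_{\beta,2},
\end{equation}
which completes (i).

\textsc{Null derivatives.} Suppose $K<\infty$. If $x<0$, then $\uL=\Dv$ and $\tau=v$. In \eqref{transport}, the data term is $\les Kv^{-2}$, and the part $u'\le v/2$ of the integral is $\les\ve_0v^{-1}$. On the remaining part, the time function is comparable to $v$. By Cauchy--Schwarz and the fluxes in $\X_{2-\delta,4}$, that part is $\les(\int Z_4\,du')^{1/2}\les\ve_0v^{-1+\delta}$. With the conjugate estimate, we obtain
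\begin{equation}\label{uLpw}
|\uL\Psi|_2\les(K+\ve_0)\tau^{-1+\delta}.
\end{equation}
If $x\ge0$, then $V(v-u')\le V(v-u)$ for $u'\le u$. So \eqref{transport} and \eqref{low} give
\begin{equation}\label{Lpw}
V^{-1}|L\Psi|_2\les K+\ve_0\tau^{1/2+\delta}.
\end{equation}
If $x<0$, the conjugate argument and Lemma~\ref{lem:bg}(ii) give
\[
V^{-1}|L\Psi|_2\les K\exp(-c\kappa v)+\ve_0\int_1^v\exp\big({-}c\kappa(v-y)\big)y^{-1/2+\delta}\,dy\les(K+\ve_0)\frac{v^{1/2+\delta}}{1+\kappa v}.
\]
By \eqref{ell} we obtain \eqref{main-tr}. Since $V^{-1}\partial_u$, $\partial_v$, and the angular directions form a regular frame at $\mathcal H^+$, the last assertion of (ii) follows from Proposition~\ref{prop:local}.
\end{proof}

\appendix

\section{Proof of the improved decay estimates}

We prove Theorem~\ref{thm:main}(iii), and with it Theorem~\ref{thm:rough2}. Assume $\|\mathbf d\|_\sharp\le\ve_0$. The main step is the bound
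\begin{equation}\label{goal}
\X_{3-4\delta,2}\les\ve_0^2 ,
\end{equation}
uniformly in $t_f$. By \eqref{master} and \eqref{main-X},
\begin{equation}\label{Idef}
\X_{3-4\delta,2}\les\ve_0^2+\mathcal J,\qquad\mathcal J\doteq\iint_{|x|\ge2R}\tau^{-3\delta}|x|^{2-\delta}|L\Psi|_2^2.
\end{equation}
As in the linear theory of \cite{AAG20}, we estimate the higher modes by commuting with $V^{-1}L$, and the spherical mean by taking $p$ close to $3$. We work in $\{x\ge R\}$, where $\tau=u$. The region $\{x\le-R\}$ is treated by conjugation. Let $\Phi=V^{-1}\Dv\Psi$. By \eqref{uLpw} and \eqref{Lpw},
\begin{equation}\label{Phi}
|\Phi|_2\les\ve_0u^{1/2+\delta},\qquad|\Du\Psi|_2|\Phi|_2\les\ve_0^2.
\end{equation}

\textsc{Step 1: Differentiating the nonlinearity.} Regard $(\Psi,Q)$ as a point in a small ball of $H^3\times\mathfrak g$. By the implicit function theorem, the small solution $B\in H^4$ of
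\[
\dv B=0,\qquad\curl B+\Pi[B_1,B_2]=\Pi\sigma
\]
is a smooth function on this ball, and so is $\sigma$. The second equation in \eqref{aeq}, the mean-free part of \eqref{hodge}, and \eqref{zeta} are linear in $a_v$, $\alpha$, and $\zeta$. They are small perturbations of invertible systems, and their coefficients are polynomials in $B,\psi,\rho,\sigma$. Their solution operators therefore depend smoothly on $(\Psi,Q)$. The formulas in the proof of Proposition~\ref{prop:structure} now show that
\[
N_+=\mathcal B(\Psi,Q)[\Du\Psi,\Dv\Psi]+V\,\mathcal C(\Psi,Q).
\]
Here $\mathcal B$ is smooth with values in the bounded bilinear maps $H^2\times H^2\to H^2$, and $\mathcal C$ is smooth with values in $H^2$. Neither depends on $(u,v)$, and $d\mathcal C(0,0)=0$ because $\mathcal C$ is at least quadratic in $\Psi$.

We use the residual gauge to set $\bar A_v=0$ at a given point, and apply the chain rule there. By \eqref{DQ}, $|\Dv\Psi|_3+|\Dv Q|\les V|\Phi|_3$. By \eqref{mixed} and \eqref{Phi}, $|\Dv\Du\Psi|_2\les\ve_0V$. Hence
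\begin{equation}\label{DN}
|\Dv(V^{-1}N_+)|_2\les|\Du\Psi|_2|\Dv\Phi|_2+\ve_0V|\Phi|_3.
\end{equation}
Likewise, \eqref{aeq} and \eqref{hodge} express $\Phi$ as the image of $V^{-1}\Xi_v$ under a bounded linear map $H^3\to H^2$ that depends smoothly on $(\Psi,Q)$. On $\{u=1\}$ this gives $|\Dv\Phi|_2\les\|D_v(V^{-1}\Xi_v)\|_3+K|\Dv\Psi|_3$, and therefore
\begin{equation}\label{Phidata}
\int_{u=1}x^{1-\delta}|\Dv\Phi|_2^2\les\ve_0^2.
\end{equation}

\textsc{Step 2: The commuted estimate.} By \eqref{bg}, the first equation in \eqref{reduced} reads
\[
\Du\Phi+2h\Phi=(\Delta-\mathbf W+Q)\Psi+V^{-1}N_+.
\]
Apply $\Dv$ and use $h'=(3W-1)V$. By \eqref{curv} and \eqref{Phi}, $[\Du,\Dv]=O(\ve_0V)$. On each mode we obtain
\[
\Du\Dv\Phi+2h\Dv\Phi+U^*\Phi=H,\qquad U^*=V\big(\max(\lambda-2,0)+(6+\theta)W\big).
\]
For $\lambda=0$ we have moved the term $-2V\Phi=-2\Dv\bar\psi$ into $H$. By \eqref{DN}, \eqref{DQ}, and \eqref{bg},
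\[
|H|_2\les|\Dv\bar\psi|+V|\Psi|_2+u^{\delta/2}k(u)|\Dv\Phi|_2+\ve_0V|\Phi|_3.
\]
We use the current \eqref{JI} for $\Phi$, with $p=1-\delta$ and with $U^*$ in place of $U$, and sum over modes with weight $(1+\lambda)^2$. Call the result $J$. The term $2h\Dv\Phi$ adds a nonnegative bulk. By Lemma~\ref{lem:bg}(iii) and \eqref{bg}, $-(x^pU^*)'\ge x^{p-1}U^*-Cx^pV^2$. Put
\[
\mathcal K=x^{-\delta}\big(|\Dv\Phi|_2^2+V|\Phi|_3^2+x^{-2}|\Phi|_2^2\big).
\]
Young's inequality and the smallness of $\ve_0$ give
\[
\Div J+c\chi\mathcal K\le C\Big(\chi x^{2-\delta}|\Dv\bar\psi|^2+u^{\delta/2}k(u)J^u+\M_{2-\delta,4}\Big).
\]
Here $\M_{2-\delta,4}$ bounds three errors: $x^pV^2|\Phi|_2^2=x^{1-\delta}|\Dv\Psi|_2^2$, the term $x^{p+1}V^2|\Psi|_2^2$, and the cutoff term $\one_{R\le x\le2R}|\Phi|_3^2$.

Multiply by the decreasing weight $u^{-3\delta}$ and integrate. The $J^u$ term is handled by Gr\"onwall's inequality and \eqref{L1}, and the data by \eqref{Phidata}. Since $x^{2-\delta}|\Dv\Psi|_2^2\les\mathcal K$, the part of $\mathcal J$ in $\{x>0\}$ is
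\begin{equation}\label{step2}
\les\ve_0^2+\mathcal J_0,\qquad\mathcal J_0\doteq\iint\chi u^{-3\delta}x^{2-\delta}|\Dv\bar\psi|^2.
\end{equation}

\textsc{Step 3: The spherical mean.} By \eqref{reduced}, Proposition~\ref{prop:structure}, and Lemma~\ref{lem:bg}(i),
\[
|\Du\Dv\bar\psi|\les x^{-3}|\Psi|_2+\ve_0V|\Psi|_3+|\Du\Psi|_2|\Dv\Psi|_2.
\]
The weight $\varpi=\chi u^{-3\delta}x^{3-\delta}$ satisfies $-\partial_u\varpi\gtrsim(x^{-1}+u^{-1})\varpi$. Integrate $\partial_u(\varpi|\Dv\bar\psi|^2)$ over $\mathcal D^{t_f}$. The data term is $\les K^2$. We apply Young's inequality, using the bulk $x^{-1}\varpi$ for the first source term and $u^{-1}\varpi$ for the other two. This gives
\[
\mathcal J_0\les\ve_0^2+\iint\chi x^{-2-\delta}|\Psi|_2^2+\ve_0^2\iint\chi u^{1-3\delta}x^{1-\delta}Z_2+\iint\chi u^{1-2\delta}k(u)^2x^{3-\delta}|\Dv\Psi|_2^2.
\]
The first integral is $\les\X_{2-\delta,4}$. The second is $\les\X_{3-4\delta,2}$ on $\{x\ge2R\}$ and $\les\X_{2-\delta,4}$ on $\{x\le2R\}$. For the third, we use \eqref{flux} where $x\le u$ and \eqref{Phi} where $x\ge u$ to get
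\[
\int_{\{u=y,\ x\ge0\}}x^{3-\delta}|\Dv\Psi|_2^2\,dx\les\ve_0^2y^{1+\delta}.
\]
The third integral is thus $\les\ve_0^2\int y^{2-\delta}k^2\,dy\les\ve_0^4$. Hence $\mathcal J_0\les\ve_0^2+\ve_0^2\X_{3-4\delta,2}$. Inserting this and its conjugate into \eqref{step2} and \eqref{Idef}, and absorbing, proves \eqref{goal}.

\textsc{Step 4: Conclusion.} Take $\beta=3-4\delta$ in \eqref{pw}, \eqref{Qvar}, and \eqref{Ebound}. We find
\[
|\Psi|_2\les\ve_0\min(\jx,\tau)^{1/2}\tau^{-3/2+5\delta/2},\qquad\dist(Q,\mathcal O)\les\ve_0^2\tau^{-2+5\delta},\qquad E(y)\les\ve_0^2y^{-3+5\delta}.
\]
This proves \eqref{main-sharp} and the energy decay.

For $x\ge0$, \eqref{reduced}, \eqref{low}, and \eqref{Lpw} now give
\[
|\Du\Dv\Psi|_0\les V|\Psi|_2+\N_2\les\ve_0V\big(u^{-1+5\delta/2}+u^{1/2+3\delta/2}k(u)\big).
\]
By Cauchy--Schwarz, $\int_1^uy^{1/2+3\delta/2}k\,dy\les\ve_0u^{2\delta}$. Integrating as in the proof of \eqref{Lpw}, and conjugating, we obtain $V^{-1}|L\Psi|_0\les\ve_0\tau^{3\delta}$. The bound for $\|\Xi\|_0$ follows from \eqref{DQ}.

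Finally, let $\kappa>0$ and $x_0=3(c\kappa)^{-1}\log(1+v)$. On $\{-x_0\le x\le0\}$ we use the bound for $|\Psi|_2$ above. On $\{x\le-x_0\}$, Lemma~\ref{lem:bg}(ii) gives $\int V\,dx\le C_\kappa v^{-3}$. Since $|L\Psi|_2\les\ve_0Vv^{1/2+\delta}$, the norm $|\Psi|_2$ changes by at most $C_\kappa\ve_0v^{-2}$ there. This proves the last assertion of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{DHRT22}
\small
\bibitem[AAG20]{AAG20} Y. Angelopoulos, S. Aretakis, and D. Gajic. Late-time asymptotics for the wave equation on extremal Reissner--Nordstr\"om backgrounds. \emph{Adv. Math.} 375 (2020).
\bibitem[AU25]{AU25} Y. Angelopoulos and R. Unger. Semilinear wave equations on extremal Reissner--Nordstr\"om black holes revisited. arXiv:2502.00210.
\bibitem[Are11]{Are11} S. Aretakis. Stability and instability of extreme Reissner--Nordstr\"om black hole spacetimes for linear scalar perturbations I, II. \emph{Comm. Math. Phys.} 307 (2011); \emph{Ann. Henri Poincar\'e} 12 (2011).
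\bibitem[BK16]{BK16} P. Bizo\'n and M. Kahl. A Yang--Mills field on the extremal Reissner--Nordstr\"om black hole. \emph{Class. Quantum Grav.} 33 (2016).
\bibitem[BRZ10]{BRZ10} P. Bizo\'n, A. Rostworowski, and A. Zengino\u{g}lu. Saddle-point dynamics of a Yang--Mills field on the exterior Schwarzschild spacetime. arXiv:1005.1708.
\bibitem[Blu08]{Blu08} P. Blue. Decay of the Maxwell field on the Schwarzschild manifold. \emph{J. Hyperbolic Differ. Equ.} 5 (2008).
\bibitem[BS06]{BS06} P. Blue and J. Sterbenz. Uniform decay of local energy and the semi-linear wave equation on Schwarzschild space. \emph{Comm. Math. Phys.} 268 (2006).
\bibitem[CC81]{CC81} Y. Choquet-Bruhat and D. Christodoulou. Existence of global solutions of the Yang--Mills, Higgs and spinor field equations in $3+1$ dimensions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 14 (1981).
\bibitem[CS97]{CS97} P. T. Chru\'sciel and J. Shatah. Global existence of solutions of the Yang--Mills equations on globally hyperbolic four dimensional Lorentzian manifolds. \emph{Asian J. Math.} 1 (1997).
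\bibitem[CT84]{CT84} W. E. Couch and R. J. Torrence. Conformal invariance under spatial inversion of extreme Reissner--Nordstr\"om black holes. \emph{Gen. Relativity Gravitation} 16 (1984).
\bibitem[DHRT22]{DHRT22} M. Dafermos, G. Holzegel, I. Rodnianski, and M. Taylor. Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes. \emph{Anal. PDE} 19 (2026); arXiv:2212.14093.
\bibitem[DR10]{DR10} M. Dafermos and I. Rodnianski. A new physical-space approach to decay for the wave equation with applications to black hole spacetimes. \emph{XVIth International Congress on Mathematical Physics} (2010).
\bibitem[EM82]{EM82} D. Eardley and V. Moncrief. The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space I, II. \emph{Comm. Math. Phys.} 83 (1982).
\bibitem[FI72]{FI72} E. D. Fackerell and J. R. Ipser. Weak electromagnetic fields around a rotating black hole. \emph{Phys. Rev. D} 5 (1972).
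\bibitem[Gaj26a]{Gaj26a} D. Gajic. Charged scalar fields on Reissner--Nordstr\"om spacetimes I: integrated energy estimates. arXiv:2603.28874.
\bibitem[Gaj26b]{Gaj26b} D. Gajic. Charged scalar fields on Reissner--Nordstr\"om spacetimes II: late-time tails and instabilities. arXiv:2603.28861.
\bibitem[Gha14]{Gha14} S. Ghanem. On uniform decay of the Maxwell fields on black hole space-times. arXiv:1409.8040.
\bibitem[GH16]{GH16} S. Ghanem and D. H\"afner. The decay of the $SU(2)$ Yang--Mills fields on the Schwarzschild black hole for spherically symmetric small energy initial data. arXiv:1604.04477.
\bibitem[GMA26]{GMA26} B. E. Gunara, Mulyanto, and F. T. Akbar. Coulomb sectors and scattering for Maxwell--Higgs fields on Schwarzschild and slowly rotating Kerr backgrounds. arXiv:2603.04202.
\bibitem[HH19]{HH19} D. H\"afner and C. Huneau. Instability of infinitely-many stationary solutions of the $SU(2)$ Yang--Mills fields on the exterior of the Schwarzschild black hole. \emph{Adv. Differential Equations} 24 (2019).
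\bibitem[HP98]{HP98} S. Hod and T. Piran. Late-time evolution of charged gravitational collapse and decay of charged scalar hair I, II. \emph{Phys. Rev. D} 58 (1998).
\bibitem[LS06]{LS06} H. Lindblad and J. Sterbenz. Global stability for charged-scalar fields on Minkowski space. \emph{Int. Math. Res. Pap.} (2006).
\bibitem[Pas19]{Pas19} F. Pasqualotto. Nonlinear stability for the Maxwell--Born--Infeld system on a Schwarzschild background. \emph{Ann. PDE} 5 (2019).
\bibitem[Ren90]{Ren90} A. D. Rendall. Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations. \emph{Proc. Roy. Soc. London A} 427 (1990).
\bibitem[ST15]{ST15} J. Sterbenz and D. Tataru. Local energy decay for Maxwell fields part I: spherically symmetric black-hole backgrounds. \emph{Int. Math. Res. Not.} (2015).
\bibitem[Uhl82]{Uhl82} K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} 83 (1982).
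\bibitem[VdM22]{VdM22} M. Van de Moortel. Decay of weakly charged solutions for the spherically symmetric Maxwell-charged-scalar-field equations on a Reissner--Nordstr\"om exterior space-time. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022); arXiv:1804.04297.
\bibitem[Yan16]{Yan16} S. Yang. Decay of solutions of Maxwell--Klein--Gordon equations with arbitrary Maxwell field. \emph{Anal. PDE} 9 (2016).
\end{thebibliography}
\end{document}
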